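\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ay}{\langle y\rangle}
\newcommand{\cO}{\mathcal{O}}

\title{Geometric transitions for infinitely many cones with holonomy $\G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct complete asymptotically conical manifolds with holonomy $\G$ whose asymptotic cones run through infinitely many local isometry types. The manifolds and the links of their cones are simply connected, and the second Betti number of the manifolds can be any positive integer. Each cone has three different desingularisations, and each of these is the collapsed limit of complete metrics with holonomy Spin(7). We obtain the metrics by inserting Taub--NUT spaces along lines in the orbit space of a highly collapsed quotient of a Bryant--Salamon manifold. The cone is not known in advance and is found together with the metric.
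\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{asymptotically conical} (AC) manifold with holonomy $\G$ or Spin(7) describes a way of smoothing an isolated conical singularity. When several such manifolds share their asymptotic cone, passing from one to another through the cone is called a \emph{geometric transition}. The basic example with holonomy $\G$ is the triple of desingularisations of the cone over $S^3\times S^3$ \cite{AMV,AW}. A transition with holonomy Spin(7) was predicted by Gukov--Sparks--Tong \cite{GST} and constructed by Lehmann \cite{Leh}.

Lehmann's two AC metrics lie at one end of families of \emph{asymptotically locally conical} (ALC) metrics, which at infinity resemble a circle bundle with fibres of constant length over a $\G$-cone. At the other end these families collapse to an AC manifold with holonomy $\G$. Foscolo \cite{Fos21} showed that, conversely, suitable circle bundles over any AC $\G$-manifold carry ALC Spin(7)-metrics. Thus AC $\G$-manifolds are basic ingredients in both exceptional geometries.

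Very few of them have been found. The three examples of Bryant--Salamon \cite{BS} from 1989 are asymptotic to the cones over $\mathbb{C}P^3$, the flag manifold $F_3$ and $S^3\times S^3$. Foscolo--Haskins--Nordstr\"om \cite{FHN21} found infinitely many more, but all their cones are finite quotients of the cone over $S^3\times S^3$. The link of a $\G$-cone is a nearly K\"ahler 6-manifold, and the only inhomogeneous simply connected links in the literature are the two of Foscolo--Haskins \cite{FH}. All these spaces were found by solving ordinary differential equations, as were the recent Spin(7) examples in \cite{Chi,SS}. A local theory with three-torus symmetry is available \cite{MaS,MN,Dix}, but to our knowledge it has not produced a new AC manifold. For the general theory of AC and ALC $\G$-manifolds see \cite{KL,FHN26}.

Our main result shows that infinitely many essentially different cones occur.

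\begin{thmx}\label{A}
For every $N\geq1$ there is a sequence of complete simply connected AC manifolds $M_k$ with holonomy $\G$ and $b_2(M_k)=N$ with the following properties.
\begin{itemize}
\item The link $\Sigma_k$ of the asymptotic cone $C_k$ of $M_k$ is a smooth simply connected nearly K\"ahler manifold with $b_2(\Sigma_k)=2N$, and $C_k$ has holonomy $\G$.
\item $\mathrm{Vol}(\Sigma_k)\to0$ as $k\to\infty$.
\item A three-torus acts effectively on $M_k$ and preserves the $\G$-structure.
\end{itemize}
In particular, for each $N$ infinitely many of the cones $C_k$ are pairwise not locally isometric.
\end{thmx}

Every one of these cones is the centre of a geometric transition.

\begin{thmx}\label{B}
Each $C_k$ is the asymptotic cone of three manifolds $M_k^1,M_k^2,M_k^3$ as in Theorem \ref{A}. The images of the restriction maps $H^3(M^a_k;\R)\to H^3(\Sigma_k;\R)$ are pairwise different. Hence no homeomorphism between two of these manifolds is the identity at infinity.
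\end{thmx}

We do not claim that the three manifolds are abstractly non-diffeomorphic. Among the previously known AC $\G$-manifolds listed above, only $\Lambda^2_-\mathbb{C}P^2$ has $b_2>0$, and one of Lehmann's families lives on a circle bundle over it. Together with Foscolo's theorem, our examples give infinitely many analogues of the collapsed end of that family.

\begin{thmx}\label{C}
Every circle bundle over $M_k^a$ with primitive first Chern class carries a family of complete ALC metrics with holonomy $\mathrm{Spin}(7)$ which collapses to $M_k^a$ with bounded curvature. Hence infinitely many $\G$-cones with smooth simply connected link occur at infinity in ALC $\mathrm{Spin}(7)$-manifolds.
\end{thmx}

\subsection*{Strategy to prove Theorems \ref{A}, \ref{B} and \ref{C}}

The Bryant--Salamon manifold $S^3\times\R^4$ has an action of $T^3$ with orbit space $\R^4$. We divide it by a large finite subgroup of $T^3$, so that the torus contains short circles in many directions. Along $N$ straight lines in $\R^4$ we let one short circle each degenerate like the circle of the Taub--NUT space. Since the lines run to infinity, this changes the topology of the link. Since the circles are short, it changes the local geometry only slightly away from the lines.

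In the language of physics we add a few D6-branes to a background with large flux, as is done for Sasakian links in \cite{GJ}. Gluing Taub--NUT spaces into a collapsed circle bundle goes back to Foscolo's work on K3 surfaces \cite{Fos19}, and the change of the torus bundle is a twist in the sense of Swann \cite{Swa}.

Two difficulties arise. The first is that the Taub--NUT space has an $L^2$ harmonic form, which would give an infinite-dimensional approximate cokernel in the usual elliptic gauge. We therefore fix no gauge. As in Joyce's construction of compact Spin(7)-manifolds \cite{Joy}, we look for a closed admissible 4-form, here on $M_k\times\R$, and we treat this as an underdetermined equation in $L^p$ with $p>3$. The harmonic form does not lie in the dual space, and the linearised operator is surjective with bounds independent of $k$.

The second difficulty is that the cone has to be found first, and that its equation has a one-dimensional obstruction space. We remove this by allowing the extra factor $\R$ to scale with an unknown exponent. A Bochner argument then shows that the exponent is the standard one and that the factor splits off.

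Section \ref{sec:twist} constructs the manifolds and approximate solutions. Sections \ref{sec:bulk} and \ref{sec:linear} treat the linearised equation, and Section \ref{sec:nonlinear} the non-linear one.

\section{Preliminaries}

\subsection{Special geometric structures in dimensions 7 and 8}

We refer to \cite{Joy} for the facts in this subsection. A $\G$-structure $\varphi$ on $M^7$ with dual 4-form $\psi$ defines the admissible 4-form $\Psi=dt\wedge\varphi+\psi$ on $M\times\R$. \emph{All tensors on $M\times\R$ will be invariant under translation in $t$}, and integrals are taken over $M$. The Laplacian is $\Delta=dd^*+d^*d$.

The admissible forms make up a submanifold of $\Lambda^4\R^8$ whose normal space is the subspace $\Lambda^4_{27}$ of the self-dual forms. Hence there is a smooth Spin(7)-equivariant map $Q$, vanishing to second order at $0$, such that for small $\alpha$
\begin{equation}\label{adm}
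\Psi+\alpha\text{ is admissible}\quad\Longleftrightarrow\quad\pi_{27}\alpha=Q(\alpha).
\end{equation}
If $d\Psi=0$, then $\Delta$ preserves $\Lambda^4_{27}$, and for sections $\zeta$ of $\Lambda^4_{27}$ and vector fields $Y$ we have
\begin{equation}\label{ident}
\pi_{27}dd^*\zeta=\tfrac12\Delta\zeta,\qquad \pi_{27}d(\iota_Y\Psi)=0.
\end{equation}
On a product, $\Lambda^4_{27}=\{dt\wedge\zeta'+*\zeta'\mid\zeta'\in\Lambda^3_{27}\}$.

\begin{lemma}\label{reg}
A closed admissible 4-form of class $W^{1,p}_{\rm loc}$, $p>8$, is smooth and parallel in harmonic coordinates, and its metric is Ricci-flat.
\end{lemma}
\begin{proof}
The tensor $\nabla\Psi$ is an algebraic function of $\Psi$ and $d\Psi$, linear in $d\Psi$. The Ricci tensor is a sum of terms linear in $\nabla d\Psi$ and terms quadratic in $d\Psi$. By approximation these identities hold for $W^{1,p}$-structures in the sense of distributions. So the metric is weakly Ricci-flat, and hence smooth in harmonic coordinates \cite{DK,Tay}. The parallel form $\Psi$ is then smooth too.
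\end{proof}

Harmonic charts are of class $W^{2,p}$, so they do not change the diffeomorphism type. Killing fields and homotheties are smooth in them. We pass to these charts without further comment.

\subsection{Asymptotic geometries}

A $\G$-cone is a cone $C=(0,\infty)\times\Sigma$ with metric $dr^2+r^2g_\Sigma$ and a conical torsion-free $\G$-structure $\varphi_C$. Equivalently, $\Sigma$ is nearly K\"ahler. Put $R=r\partial_r$. We call a tensor \emph{homogeneous of rate $\lambda$} if dilations multiply it by constants and its norm scales like $r^\lambda$. On $C\times\R$ dilations also rescale $t$. A closed homogeneous 4-form $\gamma=dt\wedge\gamma'+\gamma''$ of rate $0$ has the primitive
\[
K\gamma=-\tfrac13dt\wedge\iota_R\gamma'+\tfrac14\iota_R\gamma''.
\]

A complete $\G$-manifold $(M,\varphi)$ is \emph{AC} if the complement of a compact set can be identified with the end of a $\G$-cone such that $|\nabla^j(\varphi-\varphi_C)|=O(r^{-\delta-j})$ for some $\delta>0$ and all $j$. We extend $r$ to a positive function on $M$. A tensor on $M$ is \emph{tame} if on the end it is the sum of a homogeneous tensor of some rate $\lambda$, its \emph{conical limit}, and a term whose $j$-th derivative is $O(r^{\lambda-1-j})$ for all $j$. For the precise definition of ALC manifolds see \cite{Fos21,Leh}.

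The space $W^{j,p}_\lambda$ has the norm
\[
\|\alpha\|_{j,\lambda}^p=\sum_{i\le j}\int|r^{i-\lambda}\nabla^i\alpha|^p\,r^{-7}\,d\mathrm{vol}.
\]
For homogeneous tensors on a cone we integrate over $\{1\le r\le2\}$. On an AC 7-manifold, $\Delta\colon W^{j+2,p}_\lambda\to W^{j,p}_{\lambda-2}$ is Fredholm for $\lambda$ outside a discrete set, and its cokernel consists of the harmonic forms of rate $-5-\lambda$ \cite{LM}. For functions and $j=0$ it suffices that the metric converges in $W^{1,p}_{-\delta}$, $p>7$; compare \cite{Bar}. The space of $L^2$ harmonic 3-forms is isomorphic to $H^3_c(M;\R)$ \cite{Loc}.

\subsection{The Bryant--Salamon manifolds}\label{sec:BS}

Let $C_0$ be the cone over $\Sigma_0=\SU(2)^3/\SU(2)\cong S^3\times S^3$. It is the asymptotic cone, with rate $-3$, of three Bryant--Salamon manifolds $M_0^a\cong S^3\times\R^4$, $a=1,2,3$ \cite{BS}. They are permuted by the cyclic symmetry of $\SU(2)^3$, which acts on $H^3(\Sigma_0;\R)=\R^2$ as a rotation of order three \cite{AW}.

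The torus $T=\mathrm{U}(1)^3/\pm1$ acts effectively on all these spaces, and $\varphi$ vanishes on its orbits. We identify its Lie algebra $\mathfrak t$ with $\R^3$ so that $T=\R^3/2\pi\Z^3$ and the four circles with fixed points in $\Sigma_0$ are generated by the standard basis $w_1,w_2,w_3$ and by $w_4=-w_1-w_2-w_3$. The multi-moment maps $\nu\in\Lambda^2\mathfrak t^*\cong\mathfrak t$ and $\mu\in\R$ are defined by
\[
d\langle\nu,U\wedge V\rangle=\varphi(U,V,\cdot),\qquad d\mu=\psi(w_1,w_2,w_3,\cdot).
\]
We use the following facts from \cite[\S\S4--5]{MaS}.
\begin{itemize}
\item $(\nu,\mu)$ identifies $M_0^a/T$ with $\R^4$ and $C_0/T$ with $\R^4\setminus\{0\}$. On the free orbits it is a diffeomorphism.
\item The non-free orbits form a graph with straight edges in $\{\mu=0\}$. For $C_0$ it consists of four rays parallel to the $w_i$. For $M_0^a$ it is a tree with two trivalent vertices and four unbounded edges parallel to the $w_i$.
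\item The stabiliser of an orbit is the subtorus tangent to the edges through it. Thus it lies in the subtorus spanned by some pair $w_i,w_l$.
\end{itemize}
We also need the rigidity theorem of Moroianu--Semmelmann \cite{MoS}: on $\Sigma_0$ there is no non-zero coclosed primitive $(1,1)$-form $\alpha$ with $\Delta\alpha=12\alpha$.

\section{Twisting along lines}\label{sec:twist}

\subsection{Choice of the lattice}

Fix $N\ge1$ and primitive vectors $v_1,\dots,v_N\in\Z^3$ such that no two of the vectors $v_j,w_i$ are parallel. Let $S$ be an integer matrix with $\det(k+S)=k^3+k+1$ for all $k$. For a positive integer $k$ put
\[
\eps=1/k,\quad n=k^3+k+1,\quad\Lambda=(k+S)^{-1}\Z^3,\quad u_j=(k+S)^{-1}v_j,\quad X_j=ku_j .
\]
Then $\Gamma=2\pi\Lambda/2\pi\Z^3$ is a subgroup of $T$ of order $n$. The vector $u_j=\eps X_j$ is primitive in $\Lambda$, so it generates a circle in $T_k=T/\Gamma$. Moreover $X_j\to v_j$ as $k\to\infty$.

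\begin{lemma}\label{lattice}
If $k$ is a multiple of a suitable integer $k_0$, then $\Gamma$ acts freely on $C_0$ and on each $M_0^a$, and $w_1,w_2,w_3,u_1$ generate $\Lambda$.
\end{lemma}
\begin{proof}
The cubic $n(k)$ is irreducible, so its resultant with a non-zero integer polynomial of degree at most two is a non-zero integer. If this integer divides $k$, then $n(k)\equiv1$ modulo it, and the values of the two polynomials at $k$ are coprime.

Put $A=k+S$. The greatest common divisor of the entries of $Aw_i\times Aw_l$ divides $\det A=n$, and one entry is a non-zero polynomial of degree at most two. So we can arrange that this vector is primitive for all $i\neq l$. Then $w_i,w_l$ span a saturated sublattice of $\Lambda$, which means that $\Gamma$ meets the corresponding subtorus trivially. In the same way the $3\times3$ minors of the matrix $(A\mid v_1)$ can be made coprime, which gives the second claim.
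\end{proof}

From now on $k$ is a large multiple of $k_0$. All auxiliary choices below are made for $X_j=v_j$ and continued smoothly to nearby $X_j$. \emph{Constants are independent of $k$.} We write $M_0$ for any of the $M_0^a$.

\subsection{The twisted manifolds}

Consider the disjoint lines
\[
\ell_j=\{\nu\in\R X_j,\ \mu=j\}\subset\R^4,\qquad j=1,\dots,N .
\]
They lie in the free locus and are asymptotic to $2N$ distinct rays in the free locus of $C_0/T$. Let $P_j\subset M_0$ be the preimage of $\ell_j$. Along $\ell_j$ the functions $\mu$ and $\langle\nu,X_j\wedge U\rangle$ are constant, and $\varphi$ vanishes on the orbits. Therefore
\begin{equation}\label{iso}
\iota_{X_j}\Psi\text{ pulls back to zero on }P_j\times\R .
\end{equation}

The normal exponential map of $P_j$, an invariant orthonormal normal frame and a trivialisation of $P_j\to\ell_j$ give coordinates $(y,x,\vartheta)\in\R\times\R^3\times T$ near $P_j$. Let $\rho=|x|$, and let $\ay$ be a smooth positive function equal to $|y|$ for large $|y|$. We use these coordinates on the \emph{tube} $\{\rho<c\ay\}$ for a small constant $c$. Outside the tubes we extend $\rho$ to an invariant function comparable to $r$. On the cone we have dilation-equivariant coordinates of the same kind around the rays, with $y=\pm r$ on the rays, and we choose the two systems to be asymptotic to each other.

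Next choose disjoint properly embedded half-planes $\Pi_j\subset\R^4$ with boundary $\ell_j$ which avoid the three graphs and are asymptotic to dilation-invariant surfaces. To find them, straighten the lines outside a large ball, take half-discs in general position in the ball, push their double points out through its boundary, and extend by dilation.

We change the identification of the end of $M_0$ with $C_0$ by an equivariant diffeomorphism which differs from the identity by a relative error $O(r^{-1})$. In this way we may assume that the tube coordinates and the half-planes are exactly conical on the end. Then $\Psi$ is tame, and $r$ is comparable to $\ay$ in the tubes. The conical data are the same for $a=1,2,3$. Choose disjoint contractible neighbourhoods $W_j$ of the $\Pi_j$ in the free locus which contain the tubes and are conical at infinity. Extend the trivialisation $\vartheta$ over $W_j$, conically at infinity.

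Let $L_j\to\R^4\setminus\ell_j$ be the circle bundle of degree one on a linking sphere. It is trivial off $\Pi_j$. So it has a connection $a_j$, conical at infinity, which is trivial outside a smaller neighbourhood of $\Pi_j$ and which in the tube is the standard connection with curvature
\[
\Omega_j=\frac{\varsigma}{2\rho^3},\qquad\varsigma=x_1dx_{23}+x_2dx_{31}+x_3dx_{12}.
\]
The orientation of the $x$-coordinates is fixed in \eqref{frozen} below.

In $M_0/\Gamma$ replace $(W_j\setminus\ell_j)\times T_k$ by $(L_j\times T_k)/S^1$, where $S^1$ acts on $T_k$ through $u_j$. Over the tube, $L_j$ is an open subset of $\R\times(\mathbb{C}^2\setminus\{0\})$ and $x$ is the Hopf map. Adding $\R\times\{0\}$ gives a smooth manifold, because $u_j$ is primitive. Doing this for all $j$ gives a $T_k$-manifold $M_k=M_k^a$. The same construction on the cone gives $C_k=(0,\infty)\times\Sigma_k$, and the end of $M_k$ is identified with that of $C_k$.

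\begin{lemma}\label{top}
$M_k$ and $\Sigma_k$ are simply connected, $b_2(M_k)=N$, $b_2(\Sigma_k)=2N$ and $H^5(M_k;\R)=0$.
\end{lemma}
\begin{proof}
The non-free orbits have codimension at least four, so removing them changes neither $\pi_1$ nor $H^2$. What remains of $M_k$ is a principal $T_k$-bundle over the complement $B$ of the tree and the lines. The space $B$ is simply connected. The group $H_2(B)$ is generated by the spheres linking the edges and lines, with one relation for each vertex, so it has rank $N+3$.

The Chern class $H_2(B)\to\Lambda$ sends a linking sphere to a generator of the corresponding stabiliser. It is onto by Lemma \ref{lattice}. Hence $\pi_1(M_k)=0$, and the Serre spectral sequence gives $H^2(M_k;\R)=H^2(B;\R)/\mathfrak t^*$. The same argument applies to $\Sigma_k$, with $B$ replaced by $S^3$ minus $2N+4$ points.

The spheres linking unbounded edges and lines generate $H_2(B)$. So $H^2(M_k;\R)\to H^2(\Sigma_k;\R)$ is injective. Thus $H^2_c(M_k;\R)=0$, and Poincar\'e duality gives the last claim.
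\end{proof}

\emph{From now on all tensors are invariant under the torus.} A form $\alpha$ on $M_0\times\R$ determines a form $\alpha^\natural$ on the part $\{\rho>0\}$ of $M_k\times\R$, by substituting $d\vartheta+u_ja_j$ for $d\vartheta$ over $W_j$. Locally $\alpha^\natural=\alpha+\eps a_j\wedge\iota_{X_j}\alpha$, and therefore
\begin{equation}\label{dnat}
d(\alpha^\natural)=(d\alpha)^\natural+\eps\sum_j\Omega_j\wedge\iota_{X_j}\alpha .
\end{equation}
The form $\Psi^\natural$ is admissible, and $\natural$ is a pointwise isometry. Forms annihilated by $\iota_{X_j}$ are unchanged over $W_j$.

\subsection{An approximate solution}

We work near one line and drop the index $j$. In the tube let $\Psi_0$ be the form obtained from $\Psi$ by freezing its coefficients at $x=0$, so that they depend only on $y$. Along $P$ put $\lambda=|X|$ and $e^0=X^\flat/\lambda$. By \eqref{iso}, the orthogonal complement of $X$ in $T(P\times\R)$ is coassociative for the $\G$-structure $\iota_{X/\lambda}\Psi$. So $X,\partial_{x_1},\partial_{x_2},\partial_{x_3}$ span a Cayley plane. For one orientation of the $x$-coordinates this gives
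\begin{equation}\label{frozen}
\Psi_0=f^{1234}+e^0\wedge dx_{123}+\sum_i(e^0\wedge dx_i+dx_{jl})\wedge\sigma_i .
\end{equation}
Here $(i,j,l)$ is cyclic, the $f^a$ complete $e^0,dx_1,dx_2,dx_3$ to an orthonormal coframe along $P$, and the $\sigma_i$ are self-dual 2-forms in the $f^a$. Neither $e^0$ nor the $f^a$ involve $dx$.

Write $e^0$ also for $(e^0)^\natural$, and put
\[
m=\eps\lambda/2,\qquad h=1+m/\rho,\qquad
\Psi^{\TN}=f^{1234}+h\,e^0\wedge dx_{123}+\sum_i(e^0\wedge dx_i+h\,dx_{jl})\wedge\sigma_i .
\]
The function $m$ is comparable to $\eps r$. The form $\Psi^{\TN}$ is admissible, with orthonormal coframe $h^{-1/2}e^0$, $h^{1/2}dx_i$, $f^a$. For fixed $y$, the forms $e^0\wedge dx_i+h\,dx_{jl}$ are the Gibbons--Hawking forms of the Taub--NUT space, whose circle has length $4\pi m=2\pi\eps\lambda$. Each is the sum of $m$ times a constant K\"ahler form on $\mathbb{C}^2$ and a smooth form vanishing at the origin. Hence $\Psi^{\TN}$ extends as a smooth admissible form over $\rho=0$.

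In the next statement $\alpha=\cO(f)$ means $|\alpha|+\eps r|\nabla\alpha|\le Cf$ in the metric of $\widehat\Psi$.

\begin{proposition}\label{approx}
On $M_k\times\R$ there are a smooth admissible form $\widehat\Psi$ and a closed Lipschitz form $\widetilde\Psi$ such that
\begin{enumerate}
\item[(i)] $\widehat\Psi=\Psi^{\TN}$ where $\rho\le\eps^{1/2}\ay$, and $\widehat\Psi-\Psi^\natural=\cO(\eps r/\rho+\eps^{1/2})$ where $\rho\ge\eps r$;
\item[(ii)] $\widetilde\Psi-\widehat\Psi=\cO(\eps^{1/2})$.
\end{enumerate}
On $C_k\times\R$ there are homogeneous forms $\widehat\Psi_C,\widetilde\Psi_C$ of rate $0$ with the same properties, independent of $a$. On the end,
\begin{equation}\label{tail}
\widehat\Psi-\widehat\Psi_C=\cO(r^{-1}),\qquad(\widetilde\Psi-\widehat\Psi)-(\widetilde\Psi_C-\widehat\Psi_C)=\cO(\eps^{1/2}r^{-1}).
\end{equation}
\end{proposition}
\begin{proof}
\emph{A primitive.} Let $H$ be the homotopy operator of the contraction $x\mapsto sx$ of the tube. By \eqref{iso}, $H\iota_X\Psi$ is a primitive of $\iota_X\Psi$ in the tube. We extend it, from a smaller tube, to a tame primitive $\eta$ over $W$ with $\iota_X\eta=0$.

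In the trivialisation over $W$, an invariant form is a sum of forms on $W$ times constant forms in $d\vartheta$ and $dt$, and $d$ acts on the first factor. The purely vertical part of $\iota_X\Psi$ vanishes and $W$ is contractible. So the Poincar\'e lemma on a compact piece, followed by radial integration on the end, gives a primitive $\eta_1$ with $\iota_X\eta_1=0$. It is tame because all terms that are integrated scale with a positive power of $r$. In the tube, $\eta_1-H\iota_X\Psi$ is closed. After subtracting a constant vertical form from $\eta_1$, this difference has a tame primitive $\omega$ for the same reason. We take $\eta=\eta_1-d(\chi_0\omega)$, where $\chi_0$ is a cut-off function in $\rho/\ay$, and decrease $c$. By \eqref{frozen}, in the tube
\begin{equation}\label{eta}
\eta=\lambda\Big(\tfrac13\varsigma+\sum_ix_i\sigma_i\Big)+\eta_2,\qquad\iota_X\eta_2=0,\qquad|\eta_2|\le C\rho^2,
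\end{equation}
with $\eta_2$ smooth on $M_0\times\R$.

\emph{The forms.} By \eqref{dnat}, $\Psi^\natural-\eps\Omega\wedge\eta$ is closed. Put $b_i=x_jdx_l-x_ldx_j$ and
\[
\tau=\frac m\rho\Big(\sum_ib_i\wedge\sigma_i-\tfrac12e^0\wedge\varsigma\Big).
\]
Let $\chi$ be a cut-off function in $\rho/(\eps^{1/2}\ay)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\widetilde\Psi=\Psi^\natural-\eps\Omega\wedge\eta+d(\chi\tau),
\]
with one such pair of corrections for each line. Let $\widehat\Psi$ be the admissible form nearest to $\chi\Psi^{\TN}+(1-\chi)\Psi^\natural$.

Where $\rho\ge\eps r$, both $\eps\Omega\wedge\eta$ and $d(\chi\tau)$ are $\cO(\eps r/\rho)$, and in the tube $\Psi^{\TN}-\Psi^\natural=\cO(\eps r/\rho+\rho/r)$. This proves (i), and it proves (ii) where $\chi\ne1$.

\emph{The core.} A direct computation gives
\[
d(b_i/\rho)=dx_{jl}/\rho+x_i\varsigma/\rho^3,\qquad d(\varsigma/\rho)=2dx_{123}/\rho .
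\]
Also $\Omega\wedge\varsigma=0$ and $\eps\lambda\Omega=m\varsigma/\rho^3$. Together with \eqref{eta} this shows that, where $\chi=1$,
\[
\widetilde\Psi-\Psi^{\TN}=(\Psi-\Psi_0)^\natural-\eps\Omega\wedge\eta_2+(\text{terms of $d\tau$ with a $y$-derivative}).
\]
Expand the right side in monomials in $e^0,dx_i,f^a$. The first term has coefficients of size $\rho/r$. The others have coefficients of size $\eps$, and each of their monomials contains more factors $dx_i$ than factors $e^0$. In the metric of $\Psi^{\TN}$ we have $|e^0|=h^{1/2}$ and $|dx_i|=h^{-1/2}$. With $d_0=\rho h^{1/2}=\sqrt{\rho(\rho+m)}$, the right side is therefore bounded by
\[
C(\rho h^{1/2}/r+\eps h^{-1/2})\le Cd_0/r .
\]
The covariant derivatives of the orthonormal coframe are $O(1/d_0)$, and differentiating a coefficient costs at most a factor $C/d_0$. So the covariant derivative of the right side is $O(1/r)$. Hence $\widetilde\Psi$ extends as a Lipschitz form over $\{\rho=0\}$, and it is closed there because this set has codimension four. Since $d_0\le C\eps^{1/2}r$ in this region, (ii) follows.

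\emph{The cone.} All the ingredients are tame, and their conical limits depend only on the conical data. Applying the same formulas to the limits gives $\widehat\Psi_C$ and $\widetilde\Psi_C$. The coefficients in the estimates above differ from their limits by a relative error $O(r^{-1})$, and the Taub--NUT forms depend smoothly on $m$, $e^0$ and $f^a$. This gives \eqref{tail}.
\end{proof}

\section{The linearised equation on the Bryant--Salamon manifold and its cone}\label{sec:bulk}

Fix $p=16$, with dual exponent $q=16/15$. We treat two cases in parallel.
\begin{itemize}
\item In the \emph{conical case} we work on $C_0$ with homogeneous tensors, and we put $\delta=0$ and $\Xi_0=\frac14d\log r\wedge\iota_R\psi_C$.
\item In the \emph{complete case} we work on $M_0$, we put $\Xi_0=0$, and we fix $\delta\in(0,1)$ such that $2-\delta$ is not an exceptional rate for the Laplacian on 3-forms.
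\end{itemize}

\begin{lemma}\label{coker}
Let $\zeta$ be a closed section of $\Lambda^4_{27}$ on $C_0\times\R$, homogeneous of rate $-7$. If $\int_{1\le r\le2}\langle\zeta,\Xi_0\rangle=0$, then $\zeta=0$.
\end{lemma}
\begin{proof}
Write $\zeta=dt\wedge\zeta'+*\zeta'$. Then $\zeta'\in\Omega^3_{27}$ is closed and coclosed. The 2-form $\sigma=\iota_R\zeta'$ has rate $-6$ and satisfies $d\sigma=-4\zeta'$ and $d{*}\sigma=0$.

Decompose $\sigma=\iota_Y\varphi_C+\sigma_{14}$. Since $\zeta'$ has type $27$, the forms $\sigma\wedge\psi_C$ and $\sigma\wedge\varphi_C$ are closed. Now $*Y^\flat$ is a multiple of $\sigma\wedge\psi_C$, and $Y^\flat\wedge\psi_C$ is a linear combination of $\sigma\wedge\varphi_C$ and $*\sigma$. So $Y$ has vanishing divergence and curl. Equivalently, $Y\cdot\epsilon_0$ is a harmonic spinor, where $\epsilon_0$ is the parallel spinor.

Its Kelvin transform $r^5R\cdot Y\cdot\epsilon_0$ is harmonic of rate $0$. The squared norm of this spinor is subharmonic and dilation-invariant, hence constant, and so the spinor is parallel. As $C_0$ has holonomy $\G$, we get $Y=c_0r^{-7}R$ for a constant $c_0$. Using $\langle\zeta',\varphi_C\rangle=0$ we compute
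\[
4\langle\zeta,\Xi_0\rangle=\langle dr\wedge\zeta',dr\wedge\varphi_C\rangle=-r^{-2}\langle\sigma,\iota_R\varphi_C\rangle=-3c_0r^{-7}.
\]
Hence $c_0=0$. Thus $\sigma\in\Omega^2_{14}$ and $\iota_R\sigma=0$, which means that $\sigma=r^{-4}\alpha$ for a primitive $(1,1)$-form $\alpha$ on $\Sigma_0$. The equations $d^*\sigma=0$ and $d^*d\sigma=0$ become $d^*\alpha=0$ and $d^*d\alpha=12\alpha$. By the rigidity theorem in Section \ref{sec:BS}, $\alpha=0$.
\end{proof}

\begin{lemma}\label{bulk0}
In both cases there is a linear map $\xi\mapsto(\beta,s)$, from sections of $\Lambda^4_{27}$ to pairs of a 3-form and a real number, such that
\[
\pi_{27}(d\beta+s\Xi_0)=\xi,\qquad\|\beta\|_{j+1,1-\delta}+|s|\le C\|\xi\|_{j,-\delta}\quad(j=0,1).
\]
\end{lemma}
\begin{proof}
In the conical case $\pi_{27}d$ is a differential operator between bundles over $\Sigma_0$. Its symbol is surjective by \eqref{ident}. So it has closed range, and it has a right inverse of order $-1$ on this range. The range is the annihilator of the coclosed, equivalently closed, sections of $\Lambda^4_{27}$ of rate $-7$. By Lemma \ref{coker}, the range and $\pi_{27}\Xi_0$ span everything.

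In the complete case the cokernel of $\Delta\colon W^{j+2,p}_{2-\delta}\to W^{j,p}_{-\delta}$ on $\Lambda^4_{27}\cong\Lambda^3_{27}$ consists of harmonic 3-forms of rate $-7+\delta$. These lie in $L^2$, and they vanish because $H^3_c(S^3\times\R^4)=0$. By \eqref{ident} we can take $\beta=2d^*\Delta^{-1}\xi$ and $s=0$. In both cases averaging makes $\beta$ invariant.
\end{proof}

In order to transplant $\beta$ by \eqref{dnat} we need it to vanish along the lines. Put $\|\alpha\|_\eps=\|\alpha\|_{0,-\delta}+\eps\|r\nabla\alpha\|_{0,-\delta}$.

\begin{lemma}\label{bulk}
In both cases the equation $\pi_{27}(d\beta+s\Xi_0)=\xi$ has a solution with
\[
\|d\beta\|_\eps+\|\beta/\rho\|_{\eps,\{\rho\ge\eps r\}}+|s|\le C\|\xi\|_\eps .
\]
\end{lemma}
\begin{proof}
Start with $\beta$ from Lemma \ref{bulk0}, so that $\|\beta\|_{1,1-\delta}+\eps\|\beta\|_{2,1-\delta}\le C\|\xi\|_\eps$. We modify it in each tube.

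Consider the orbits of $T\times\R$. The purely vertical part of a 3-form has four components, and for $\iota_Y\Psi$ these are, up to sign, $d\nu(Y)$ and $d\mu(Y)$. So there is a unique horizontal vector field $Y$ in the tube for which $\beta-\iota_Y\Psi$ has no purely vertical part. Cut $Y$ off and put $\beta_1=\beta-\iota_Y\Psi$. The form $\beta_1$ obeys the same bounds as $\beta$, and $\pi_{27}d\beta_1=\pi_{27}d\beta$ by \eqref{ident}.

The pull-back of $\beta_1$ to $P\times\R$ has the form $dy\wedge b(y)$ with $b$ vertical. It equals $dB$, where $B=\int_0^yb$; in the conical case we integrate from the vertex. Since $p>3$, the trace theorem bounds $b$ in the weighted $L^p$ space on the line. The weights of the components of $B$ are $r^{3-\delta}$ and $r^{4-\delta}$. These exponents are positive, so Hardy's inequality gives $\|B\|_{1,2-\delta}\le C\|\beta_1\|_{1,1-\delta}$ on the tube.

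The homotopy formula reads $\beta_1=d(H\beta_1+B)+Hd\beta_1$. With a cut-off function $\chi_0$ in $\rho/\ay$, replace $\beta$ by
\[
\beta_1-d\big(\chi_0(H\beta_1+B)\big)=(1-\chi_0)\beta_1+\chi_0Hd\beta_1-d\chi_0\wedge(H\beta_1+B).
\]
Its differential is $d\beta_1$. For any form $\gamma$ we have
\[
|H\gamma|(y,x)\le C\rho\int_0^1|\gamma|(y,sx)\,ds,\qquad|\nabla H\gamma|(y,x)\le C\int_0^1(|\gamma|+\rho|\nabla\gamma|)(y,sx)\,ds .
\]
The substitution $x\mapsto sx$ increases $L^p$ norms by at most a factor $Cs^{-3/p}$, which is integrable. This gives the estimate.
\end{proof}

\section{The linearised equation on the twisted manifolds}\label{sec:linear}

\subsection{The Taub--NUT model}

Let $\TN$ be the Taub--NUT space with potential $h=1+1/\rho$, and give $\TN\times\R^4$ its product Spin(7)-structure. Split $\R^4=\R_y\times\R^3$. We consider forms invariant under the circle and under $\R^3$, and we take norms over $\TN\times\R_y$. Let $\mathcal W$ be the space of sections $\xi$ of $\Lambda^4_{27}$ for which $(1+|y|)(|\xi|+|\nabla\xi|)$ lies in $L^p$.

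\begin{lemma}\label{dense}
The forms $\pi_{27}d\beta$, with $\beta$ smooth and compactly supported in $\TN\times\R_y$, are dense in $\mathcal W$.
\end{lemma}
\begin{proof}
A functional annihilating these forms is a distributional section $\zeta$ of $\Lambda^4_{27}$ with $d^*\zeta=0$. As $\zeta$ is self-dual, it is harmonic. By elliptic estimates on unit balls, $(1+|y|)^{-1}\zeta$ lies in $L^q$ and in $L^\infty$, and hence in $L^2$.

The components of $\zeta$ are thus tempered functions of $y$ with values in the $L^2$ forms on $\TN$, and they satisfy $\partial_y^2\zeta=\Delta_{\TN}\zeta$. Since $\Delta_{\TN}+\kappa^2$ is invertible for real $\kappa\neq0$, their Fourier transforms in $y$ are supported at the origin. So $\zeta$ is a polynomial in $y$, and the $L^q$ bound forces it to be constant.

Its components are therefore $L^2$ harmonic forms on $\TN$ which lie in $L^q$. By Hitchin \cite{Hit}, every $L^2$ harmonic form on $\TN$ is a multiple of $d(h^{-1}e^0)$. The norm of this form is a constant times $(1+\rho)^{-2}$, and $\TN$ has cubic volume growth. So it does not lie in $L^q$ for $q\le3/2$, and $\zeta=0$.
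\end{proof}

\begin{lemma}\label{core}
Given a compact set $Z\subset\TN\times\R_y$ and $\theta>0$, there are a compact set $Z'$ and a constant $C'$ with the following property. For each $\xi\in\mathcal W$ supported in $Z$ there is a 3-form $\beta$ supported in $Z'$ with
\[
\|\beta\|_{W^{2,p}}\le C'\|\xi\|_{\mathcal W},\qquad\|\pi_{27}d\beta-\xi\|_{\mathcal W}\le\theta\|\xi\|_{\mathcal W}.
\]
\end{lemma}
\begin{proof}
Let $G$ be an invariant properly supported parametrix for $\Delta$ on $\Lambda^4_{27}$, and put $\beta_0=2d^*G\xi$. As $\xi$ ranges over the unit ball, the remainders $\xi-\pi_{27}d\beta_0$ form a precompact subset of $\mathcal W$ by \eqref{ident}. By Lemma \ref{dense} this set has a finite $\theta$-net consisting of forms $\pi_{27}d\beta_1$ with $\beta_1$ smooth and compactly supported. Take $\beta=\beta_0+\beta_1$ for a suitable $\beta_1$.
\end{proof}

\subsection{Uniform surjectivity}

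We now work on $C_k$ with $\widehat\Psi_C$ in the conical case, and on $M_k$ with $\widehat\Psi$ in the complete case. These forms define the metric and the projection $\pi_{27}$. Put
\[
\|\alpha\|^p=n\int\big(|\alpha|^p+|\eps r\nabla\alpha|^p\big)r^{\delta p-7}\,d\mathrm{vol},
\]
where in the conical case we integrate over $\{1\le r\le2\}$. The factor $n$ compensates for the quotient by $\Gamma$. On $\{\rho\ge\eps r\}$ this norm is uniformly equivalent to $\|\cdot\|_\eps$. In the tubes the measure $n\,d\mathrm{vol}$, integrated over the orbits, is uniformly equivalent to $r^3h\,dx\,dy$.

Write $\widetilde\Psi_C=dt\wedge\tilde\varphi_C+\tilde\psi_C$. In the conical case put $\Xi=\frac14d\log r\wedge\iota_R\tilde\psi_C$, and in the complete case put $\Xi=0$. By Proposition \ref{approx} we have $\Xi=\cO(1)$, and $\Xi-\Xi_0^\natural=\cO(\eps r/\rho+\eps^{1/2})$ where $\rho\ge\eps r$.

\begin{proposition}\label{surj}
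For large $k$ and every section $\xi$ of $\Lambda^4_{27}$ with $\|\xi\|<\infty$ there are a closed 4-form $\gamma$ and $s\in\R$ with
\[
\pi_{27}(\gamma+s\Xi)=\xi,\qquad\|\gamma\|+|s|\le C\|\xi\| .
\]
\end{proposition}
\begin{proof}
It suffices to solve the equation up to an error of norm $\frac12\|\xi\|$, since we can then sum a geometric series.

\emph{Away from the lines.} For $L$ large let $\chi_L$ be a cut-off function which is $0$ where $\rho\le L\eps\ay$ and $1$ where $\rho\ge2L\eps\ay$. Transfer $\chi_L\xi$ to the untwisted space by $\natural$, project it to the bundle $\Lambda^4_{27}$ of that space, and apply Lemma \ref{bulk}. With the resulting pair $(\beta,s)$ put
\[
\gamma_1=d(\chi_L\beta^\natural)=\chi_L(d\beta)^\natural+d\chi_L\wedge\beta^\natural+\eps\chi_L\sum_j\Omega_j\wedge\iota_{X_j}\beta .
\]
Here $|d\chi_L|\le C/\rho$ and $\eps|\Omega_j||X_j|\le C\eps r/\rho^2$. So Lemma \ref{bulk} gives $\|\gamma_1\|+|s|\le C\|\xi\|$, and the last term has norm at most $CL^{-1}\|\xi\|$.

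Let $e=\xi-\pi_{27}(\gamma_1+s\Xi)$. On the support of $\chi_{2L}$ we have $\chi_L=1$. There the two projections $\pi_{27}$, as well as the forms $\Xi$ and $\Xi_0^\natural$, differ by $\cO(L^{-1}+\eps^{1/2})$. Hence
\[
\|\chi_{2L}e\|\le C(L^{-1}+\eps^{1/2})\|\xi\| .
\]
Fix $L$ such that this is at most $\frac14\|\xi\|$ for large $k$. The rest $e'=(1-\chi_{2L})e$ is supported where $\rho\le4L\eps\ay$, and $\|e'\|\le C\|\xi\|$.

\emph{Near the lines.} On each line choose points $y_i$ whose spacing is comparable to $m(y_i)$. Use a subordinate partition of unity in $y$ to write $e'=\sum e_i$. Then $\sum\|e_i\|^p\le C\|e'\|^p$.

Rescale lengths near $y_i$ by $m(y_i)^{-1}$, and unwrap the two circles of $T_k$ complementary to $u_j$. If the coefficients of $\Psi^{\TN}$ are frozen at $y_i$, we obtain exactly the model $\TN\times\R^4$, after a linear change of the coordinates $\vartheta,t,y$. Invariant forms correspond to invariant forms. The coefficients vary on the scale $r$, so on any fixed compact subset of the model the rescaled structure differs from the model by $O(\eps)$ in $C^2$, uniformly in $i$. All $e_i$ are supported in one compact set $Z$, which depends only on $L$.

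Apply Lemma \ref{core} to the projection of $e_i$ to the model bundle $\Lambda^4_{27}$. This gives 3-forms $\beta_i$ supported in $Z'$, which for large $k$ we can regard as forms on the twisted space. Put $\gamma_2=\sum d\beta_i$. The supports overlap a bounded number of times, so $\|\gamma_2\|\le C(\theta)\|e'\|$.

Let $g_i$ be the model error in Lemma \ref{core}. Near $y_{i'}$, the weight $1+|y|$ of the $i$-th model is comparable to $1+|i-i'|$. H\"older's inequality gives
\[
\Big|\sum_ig_i\Big|^p\le\Big(\sum_i(1+|i-i'|)^{-q}\Big)^{p/q}\sum_i(1+|i-i'|)^p|g_i|^p,
\]
and the same holds for the derivatives. The first sum converges. Therefore
\[
\|\pi_{27}\gamma_2-e'\|\le\big(C\theta+C(\theta)\eps\big)\|e'\| ,
\]
where the first constant does not depend on $\theta$. We choose $\theta$ small and then $k$ large, so that this is at most $\frac14\|\xi\|$.

In the conical case we make all choices in this step periodic under $r\mapsto2r$ and then average $\gamma_2$ over the dilations. This makes $\gamma_2$ homogeneous and does not increase the norms. Finally put $\gamma=\gamma_1+\gamma_2$.
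\end{proof}

\section{Analysis of the non-linear equation}\label{sec:nonlinear}

Let $\|\cdot\|_i$ be the norm $\|\cdot\|$ with $\delta=0$, taken over the $i$-th dyadic annulus or over the compact core. Every point has a neighbourhood which is covered by a ball of radius comparable to $\eps r$, with uniformly bounded geometry at that scale. The integral of an invariant non-negative function over this ball is at most a constant times its integral against $n\,d\mathrm{vol}$ over the union of the orbits meeting the ball. So the Sobolev inequality gives, on each annulus,
\begin{equation}\label{sob}
\sup|\alpha|\le C\eps^{-7/p}\|\alpha\|_i,\qquad\|Q(\alpha)-Q(\alpha')\|_i\le C\eps^{-7/p}(\|\alpha\|_i+\|\alpha'\|_i)\|\alpha-\alpha'\|_i .
\end{equation}
The second estimate holds when $\alpha$ and $\alpha'$ are pointwise small. Note that $\eps^{1/2-7/p}=\eps^{1/16}\to0$.

We use the following standard form of the implicit function theorem. Let $D$ be a bounded linear map of Banach spaces such that every $\xi$ has a preimage of norm at most $C\|\xi\|$. Let $F$ have Lipschitz constant at most $1/(2C)$ on the ball of radius $2C\|F(0)\|$. Then $Dz=F(z)$ has a solution in this ball. It is the limit of a sequence with $z_0=0$, in which $z_1$ is such a preimage of $F(0)$ and $z_{i+1}-z_i$ is such a preimage of $F(z_i)-F(z_{i-1})$.

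\subsection{The cone}

\begin{proposition}\label{cone}
For large $k$ there is a closed homogeneous form $\gamma_C$ on $C_k\times\R$ with $\|\gamma_C\|\le C\eps^{1/2}$ such that $\Psi'=\widetilde\Psi_C+\gamma_C$ is admissible. The vector field $\partial_t$ is parallel for $\Psi'$, and the torsion-free $\G$-structure $\varphi'=\iota_{\partial_t}\Psi'/|\partial_t|$ makes $C_k$ a $\G$-cone.
\end{proposition}
\begin{proof}
\emph{Step 1: the equation with a free exponent.} For a closed homogeneous form $\gamma=dt\wedge\gamma'+\gamma''$ and $s\in\R$ put
\[
\alpha=(\widetilde\Psi_C-\widehat\Psi_C)+\gamma+s\Xi+\tfrac s4d\log r\wedge\iota_R\gamma''.
\]
The equation $\pi_{27}\alpha=Q(\alpha)$ has the form $D(\gamma,s)=F(\gamma,s)$, with $D$ as in Proposition \ref{surj}. Proposition \ref{approx} gives $\|F(0)\|\le C\eps^{1/2}$. By \eqref{sob}, $F$ has Lipschitz constant $O(\eps^{1/16})$ on balls of radius $O(\eps^{1/2})$. So there is a solution with $\|\gamma\|+|s|\le C\eps^{1/2}$.

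By \eqref{adm} the form $\widehat\Psi_C+\alpha=dt\wedge\varphi_1+\psi_1$ is admissible. Here $\varphi_1=\tilde\varphi_C+\gamma'$ is closed, and
\[
r^s\psi_1=d\big(\tfrac14r^s\iota_R(\tilde\psi_C+\gamma'')\big).
\]
Hence $\Psi_s=dt\wedge\varphi_1+r^s\psi_1$ is closed. It is also admissible, since pointwise it arises from an admissible form by rescaling $dt$ and multiplying by a positive number. By Lemma \ref{reg} it defines a smooth Ricci-flat metric.

\emph{Step 2: $s=0$.} The dilations $(r,t)\mapsto(\lambda r,\lambda^{1+s}t)$ multiply $\Psi_s$ by $\lambda^{4+s}$ and the metric by $\lambda^{2+s/2}$. Say that a function has degree $b$ if they multiply it by $\lambda^b$. For a $t$-invariant function $f$ of degree $-(5+s/2)$, the flux of $\nabla f$ through a level set of $r$, per unit of $t$, does not depend on the level. So
\begin{equation}\label{flux}
\int_{1\le r\le2}\Delta f=0 .
\end{equation}
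It follows that a $t$-invariant subharmonic function $f\geq0$ of small negative degree vanishes. Indeed, \eqref{flux} applies to some power $f^\theta$ with $\theta>2$, and $-\Delta f^\theta\ge\theta(\theta-1)f^{\theta-2}|\nabla f|^2$. So $f$ is constant, and hence zero.

By Bochner's formula the squared norms of Killing fields and of harmonic 1-forms are subharmonic. The function $|\partial_t|^2$ has degree $-3s/2$, which excludes $s>0$.

Suppose $s<0$. If $\tilde t$ is a harmonic function of degree $1+s$ whose differential is $t$-invariant, then $|d\tilde t|^2$ has degree $3s/2<0$, and so $\tilde t=0$. In particular, $\Delta$ is injective on $t$-invariant functions of degree $1+s$. On these functions it is a scalar elliptic operator on $\Sigma_k$, of index zero. So we can solve $\Delta u=-\Delta t$. Then $\tilde t=t+u$ is a non-zero harmonic function of the kind just excluded.

Thus $s=0$, and we put $\gamma_C=\gamma$. Now $|\partial_t|^2$ is subharmonic and dilation-invariant. It is therefore a constant $c_1^2$, and $\partial_t$ is parallel by Bochner's formula. The closed homogeneous form $\partial_t^\flat-c_1^2dt$ is exact, so
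\begin{equation}\label{split}
\partial_t^\flat=c_1^2\,d(t+u)
\end{equation}
with $u$ a function of degree one on $C_k$. Hence $\Psi'$ is the product of $\R$ and the torsion-free $\G$-structure $\varphi'$.

\emph{Step 3: $\varphi'$ is conical.} The dilations are homotheties of the metric $g'$ of $\varphi'$, but we do not yet know that they are generated by a gradient. On functions of degree $0$, $r^2\Delta$ is an elliptic operator on $\Sigma_k$ without zeroth order term. So its adjoint has a positive function in its kernel. This is a positive harmonic function $G$ of degree $-5$. Put $b=G^{-1/5}$ and $w=|\nabla b|^2$. On a Ricci-flat 7-manifold, Colding's identity \cite{Col} states that
\[
-\Delta(wG)=\tfrac12b^{-7}\,|\mathrm{Hess}\,b^2-2w\,g'|^2 .
\]
The function $wG$ has degree $-5$, so by \eqref{flux} both sides vanish. Then $wG$ is a multiple of $G$ by the maximum principle. So $w$ is constant and $\mathrm{Hess}\,b^2=2wg'$. Thus $g'$ is a cone metric with radius $b/\sqrt w$, and its link is diffeomorphic to $\Sigma_k$. As $\varphi'$ is parallel, it is a conical $\G$-structure.
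\end{proof}

\subsection{The complete metrics}

\begin{proposition}\label{complete}
For large $k$, each $M_k^a$ carries a torsion-free AC $\G$-structure which is invariant under $T_k$ and asymptotic to $(C_k,\varphi')$.
\end{proposition}
\begin{proof}
\emph{Step 1: a closed admissible form.} Let $\chi_\infty$ be a fixed cut-off function in $r$, supported in the end and equal to $1$ for large $r$. Put
\[
\alpha_1=\widetilde\Psi-\widehat\Psi+d(\chi_\infty K\gamma_C),\qquad E=\pi_{27}\alpha_1-Q(\alpha_1).
\]
We have $\|\alpha_1\|_i\le C\eps^{1/2}$ for all $i$. On the cone the analogue of $E$ vanishes. So \eqref{tail} gives $\|E\|_i\le C\eps^{1/2}2^{-i}$, and $\|E\|\le C\eps^{1/2}$ because $\delta<1$. By Proposition \ref{surj} and \eqref{sob}, the equation
\[
\pi_{27}\gamma=-E+Q(\alpha_1+\gamma)-Q(\alpha_1)
\]
has a closed solution with $\|\gamma\|\le C\eps^{1/2}$. The form $\Psi''=\widehat\Psi+\alpha_1+\gamma$ is closed and admissible. Its metric is complete, being uniformly equivalent to that of $\widehat\Psi$. From now on $k$ is fixed. On the end, $\Psi''-\Psi'\in W^{1,p}_{-\delta}$. By Lemma \ref{reg}, $\Psi''$ is smooth and Ricci-flat.

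\emph{Step 2: splitting.} With $u$ from \eqref{split}, we have $\Delta(t+\chi_\infty u)\in W^{0,p}_{-1-\delta}$ for the metric of $\Psi''$. Choose a generic $\delta'\in(0,\delta)$. The Laplacian on $t$-invariant functions maps $W^{2,p}_{1-\delta'}$ onto $W^{0,p}_{-1-\delta'}$, because its cokernel consists of decaying harmonic functions, which vanish by the maximum principle. So there is a harmonic function $\tilde t=t+\chi_\infty u+u'$ with $|du'|\to0$ at infinity.

The 1-form $\partial_t^\flat-c_1^2d\tilde t$ is harmonic, $t$-invariant, and tends to zero at infinity. Its squared norm is subharmonic, so it vanishes. Thus the Killing field $\partial_t$ is a gradient, and hence parallel, of length $c_1$. Therefore $\varphi''=\iota_{\partial_t}\Psi''/c_1$ is a complete invariant torsion-free $\G$-structure on $M_k$ with $\varphi''-\varphi'\in W^{1,p}_{-\delta}$.

\emph{Step 3: higher derivatives.} Cover the end by small balls of radius comparable to $r$, rescaled to unit size. On each ball take harmonic coordinates for the cone metric, and take the harmonic functions for the metric of $\varphi''$ with the same boundary values. The two coordinate systems differ by $O(r^{-\delta})$ in $W^{2,p}$.

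Written in their own coordinates, the two metrics solve the same elliptic system and differ by $O(r^{-\delta})$ in $W^{1,p}$. Hence they differ by $O(r^{-\delta})$ in every $C^j$ on a smaller ball, and so do the two parallel 3-forms. Matching the coordinates gives smooth local maps $F_i$ with $F_i^*\varphi''-\varphi'=O(r^{-\delta})$ in every $C^j$.

On overlaps, $F_i^{-1}F_{i'}$ is $O(r^{-\delta})$-close to the identity in $C^1$. By the transformation law for Christoffel symbols the same holds in every $C^j$. Patching the $F_i$ with a partition of unity gives the identification required in the definition of an AC manifold.
\end{proof}

\subsection{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{A}]
Let $k$ run through the large multiples of $k_0$. The metrics are given by Propositions \ref{cone} and \ref{complete}, and the topological statements by Lemma \ref{top}.

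A simply connected $\G$-manifold whose holonomy is a proper subgroup of $\G$ has a parallel 1-form \cite{Joy}. A parallel 1-form on $M_k$ gives one on $C_k$ in the limit. By Obata's theorem $\Sigma_k$ would then be the round sphere, contradicting $b_2(\Sigma_k)>0$. So both $M_k$ and $C_k$ have holonomy $\G$.

The metric of $\Psi'$ is uniformly equivalent to that of $\widehat\Psi_C$. So $|dr|\le C$, and the unit ball about the vertex of $C_k$ lies in $\{r\le C\}$. This set has volume at most $C/n$. Hence $\mathrm{Vol}(\Sigma_k)\le Ck^{-3}$, and infinitely many volumes occur.

Finally, a cone which is not flat determines its radial function locally, since the difference of two vector fields with covariant derivative equal to the identity is parallel. So locally isometric cones $C_k$ have locally isometric links. Compact simply connected Einstein manifolds which are locally isometric are isometric, because they are real analytic. This proves the last statement.
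\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The cone in Proposition \ref{cone} does not depend on $a$. Let $\varphi^a$ be the Bryant--Salamon form on $M_0^a$. It calibrates the zero section, so its class restricts to a non-zero class in $H^3(\Sigma_0;\R)$. The three classes are permuted by a rotation of order three, so any two of them are independent. Hence $\int_{\Sigma_0}\varphi^a\wedge\varphi^b\neq0$ for $a\ne b$.

The forms $\tilde\varphi^a=\iota_{\partial_t}\widetilde\Psi$ are closed on $M_k^a$. Consider a fixed level set of $r$ in the common end. By Proposition \ref{approx} the $\tilde\varphi^a$ are uniformly bounded on it. They differ from $(\varphi^a)^\natural$ by $O(\eps^{1/2})$ outside the set $\{\rho\le\eps^{1/2}r\}$, whose volume is $o(1/n)$. Therefore
\[
n\int_{\Sigma_k}\tilde\varphi^a\wedge\tilde\varphi^b\longrightarrow\int_{\Sigma_0}\varphi^a\wedge\varphi^b\ne0 .
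\]
By Stokes' theorem the intersection form of $\Sigma_k$ vanishes on the image of $H^3(M_k^a;\R)$. So for large $k$ the class of $\tilde\varphi^b$ does not lie in this image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $(M,\varphi)$ be an AC manifold with holonomy $\G$, and consider a circle bundle over $M$ with simply connected total space and $c_1\cup[\varphi]=0$ in $H^5(M;\R)$. Foscolo \cite[Theorem A]{Fos21} proves that the total space carries complete ALC metrics with holonomy Spin(7) which collapse to $M$ with bounded curvature. By Lemma \ref{top} we have $H^2(M_k^a;\Z)\cong\Z^N$ and $H^5(M_k^a;\R)=0$, and the total space is simply connected if $c_1$ is primitive. So his theorem applies.
\end{proof}

\begin{thebibliography}{FHN26}
\bibitem[AMV]{AMV} M.~Atiyah, J.~Maldacena and C.~Vafa, \emph{An M-theory flop as a large $N$ duality}, J. Math. Phys. \textbf{42} (2001).
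\bibitem[AW]{AW} M.~Atiyah and E.~Witten, \emph{M-theory dynamics on a manifold of $G_2$ holonomy}, Adv. Theor. Math. Phys. \textbf{6} (2002).
\bibitem[Bar]{Bar} R.~Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986).
\bibitem[BS]{BS} R.~Bryant and S.~Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58} (1989).
\bibitem[Chi]{Chi} H.~Chi, \emph{Cohomogeneity one Spin(7) metrics with generic Aloff--Wallach spaces as principal orbits}, arXiv:2512.21267.
\bibitem[Col]{Col} T.~Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. \textbf{209} (2012).
\bibitem[DK]{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981).
\bibitem[Dix]{Dix} K.~Dixon, \emph{Global properties of toric nearly K\"ahler manifolds}, arXiv:2002.04534.
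\bibitem[Fos19]{Fos19} L.~Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. \textbf{112} (2019).
\bibitem[Fos21]{Fos21} L.~Foscolo, \emph{Complete noncompact Spin(7) manifolds from self-dual Einstein 4-orbifolds}, Geom. Topol. \textbf{25} (2021).
\bibitem[FH]{FH} L.~Foscolo and M.~Haskins, \emph{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. \textbf{185} (2017).
\bibitem[FHN21]{FHN21} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Infinitely many new families of complete cohomogeneity one $G_2$-manifolds}, J. Eur. Math. Soc. \textbf{23} (2021).
\bibitem[FHN26]{FHN26} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, \emph{Complete noncompact $G_2$-manifolds with ALC asymptotics}, arXiv:2604.14704.
\bibitem[GJ]{GJ} D.~Gaiotto and D.~Jafferis, \emph{Notes on adding D6 branes wrapping $\mathbb{RP}^3$ in $AdS_4\times\mathbb{CP}^3$}, J. High Energy Phys. (2012).
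\bibitem[GST]{GST} S.~Gukov, J.~Sparks and D.~Tong, \emph{Conifold transitions and five-brane condensation in M-theory on Spin(7) manifolds}, Classical Quantum Gravity \textbf{20} (2003).
\bibitem[Hit]{Hit} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. \textbf{211} (2000).
\bibitem[Joy]{Joy} D.~Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford University Press, 2000.
\bibitem[KL]{KL} S.~Karigiannis and J.~Lotay, \emph{Deformation theory of $G_2$ conifolds}, Comm. Anal. Geom. \textbf{28} (2020).
\bibitem[Leh]{Leh} F.~Lehmann, \emph{Geometric transitions with Spin(7) holonomy via a dynamical system}, arXiv:2012.11758.
\bibitem[Loc]{Loc} R.~Lockhart, \emph{Fredholm, Hodge and Liouville theorems on noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{301} (1987).
\bibitem[LM]{LM} R.~Lockhart and R.~McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{12} (1985).
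\bibitem[MaS]{MaS} T.~B.~Madsen and A.~Swann, \emph{Toric geometry of $G_2$-manifolds}, Geom. Topol. \textbf{23} (2019).
\bibitem[MN]{MN} A.~Moroianu and P.-A.~Nagy, \emph{Toric nearly K\"ahler manifolds}, Ann. Global Anal. Geom. \textbf{55} (2019).
\bibitem[MoS]{MoS} A.~Moroianu and U.~Semmelmann, \emph{The Hermitian Laplace operator on nearly K\"ahler manifolds}, Comm. Math. Phys. \textbf{294} (2010).
\bibitem[SS]{SS} S.~Salamon and R.~Singhal, \emph{New inhomogeneous nearly $G_2$-metric on the Berger space and a sine cone desingularisation}, arXiv:2609.37265.
\bibitem[Swa]{Swa} A.~Swann, \emph{Twisting Hermitian and hypercomplex geometries}, Duke Math. J. \textbf{155} (2010).
\bibitem[Tay]{Tay} M.~Taylor, \emph{Tools for PDE}, American Mathematical Society, 2000.
\end{thebibliography}

\end{document}
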